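\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}

\title{The Golod--Shafarevich bound on Quillen homology is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theorem of Golod and Shafarevich says that a finite-dimensional graded associative algebra with $d$ generators needs more than $d^2/4$ relations. We prove that this bound is attained exactly: for every $d$ and over every field, we give an explicit finite-dimensional algebra with $d$ generators and $\lfloor d^2/4\rfloor+1$ quadratic relations. Hence a generic quadratic algebra with $d$ generators and $r$ relations is finite-dimensional if and only if $r>d^2/4$, which is the dichotomy predicted by Anick's conjecture. The construction adjoins two generators at a time. We first use binomial relations to control normal forms, then deform the old relations, and show that the result is finite-dimensional precisely when a certain system of matrix equations has no non-zero solution. As applications, we determine when the diagonal part of the Quillen homology of a generic quadratic algebra is finite-dimensional, and find the exact frustration threshold for generic translation-invariant spin chains.
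\end{abstract}

\section*{Introduction}

\subsection*{Context and the main result}

Let $A$ be a connected graded associative algebra over a field $\kk$. Its Quillen homology $H^Q_i(A)=\Tor^A_i(\kk,\kk)$, $i\ge1$, provides the generators of the minimal model of $A$. The first group records the generators of $A$, the second records the defining relations, and the later ones record relations between relations. Gr\"obner bases give an effective way to pass from an algebra to this homology. That passage was found by Anick~\cite{Anick86}, and was extended by Dotsenko and Khoroshkin~\cite{DK} to operads, of which associative algebras are the unary case.

This paper concerns the opposite direction: which homology can an algebra of a given size have? The basic restriction is the theorem of Golod and Shafarevich~\cite{GS}, in the form due to Gasch\"utz and Vinberg~\cite{Vinberg}. If $A\ne\kk$ is finite-dimensional, then
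\begin{equation}\label{eq:GS}
\dim H^Q_2(A)>\tfrac14\bigl(\dim H^Q_1(A)\bigr)^2 .
\end{equation}
This inequality underlies the solutions of the class field tower problem and of the general Burnside problem; see the survey~\cite{Ershov}. Whether it can be improved is an old question.

For quadratic algebras there is a precise expectation, usually called Anick's conjecture; see \cite{Anick82,Anick87} and \cite[Chapter~6]{PP}. It says that the Hilbert series of a generic algebra with $d$ generators and $r$ quadratic relations is the series $(1-dt+rt^2)^{-1}$, truncated at its first non-positive coefficient. Such a coefficient exists exactly when $r>d^2/4$. The conjecture therefore predicts that a generic algebra becomes finite-dimensional as soon as \eqref{eq:GS} allows it. We prove this prediction.

\begin{maintheorem}
Let $\kk$ be any field, and let $d\ge1$. A finite-dimensional $\kk$-algebra with $d$ generators and $r$ linearly independent quadratic relations exists if and only if $d^2/4<r\le d^2$.
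\end{maintheorem}

The examples are explicit. For $d=2m$ the generators are $x_1,y_1,\ldots,x_m,y_m$, and the $m^2+1$ relations are
\begin{gather*}
x_jx_i=y_ix_j,\qquad y_jx_i=y_iy_j\qquad(1\le j<i\le m),\\
y_ix_i=x_{i+1}^2+y_{i+1}^2\quad(1\le i<m),\qquad y_mx_m=0,\\
y_1^2+x_1^2+x_2^2+\cdots+x_m^2=0 .
\end{gather*}

\subsection*{Methods}

As in~\cite{Anick86,DK}, we first work with relations that are combinatorially transparent, and then restore lower terms. Given a finite-dimensional quadratic algebra with $d$ generators, we adjoin two generators $x,y$ subject to
\[
yx=0,\qquad vx=yv\quad\text{for every old generator }v .
\]
These are $d+1$ new relations, and $d+1$ is exactly the difference $(d+2)^2/4-d^2/4$. They let the old relations act across the new letters. As a result, the only remaining source of infinite dimension is the powers of $x$ and $y$.

No relation is left to kill those powers. Instead, we deform each old relation $\rho=0$ into $\rho=p(\rho)x^2+q(\rho)y^2$, where $p$ and $q$ are linear forms. The key result, Theorem~\ref{th:criterion}, says that $x$ and $y$ become nilpotent if and only if the old relations cannot be solved by matrices in a two-periodic manner, with the scalars $p$ and $q$ on the right-hand side. A short argument then shows that the new algebra again admits such unsolvable right-hand sides, so the construction can be repeated.

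\subsection*{Related results}

Wisliceny proved that the constant $1/4$ in \eqref{eq:GS} is asymptotically correct, for pro-$p$ groups and Lie algebras in~\cite{Wis81} and for associative algebras in~\cite{Wis90}. His examples have about $d^2/4+d/2$ relations. The closest earlier result that we know is due to Iyudu and Shkarin~\cite{IS12}, who constructed finite-dimensional quadratic algebras with $\lfloor(d^2+d)/4\rfloor+1$ relations. Their relations have the form $uv=0$ or $uv=u'v'$, and they proved that no smaller number is possible with relations of that form. For small $d$, generic Hilbert series can be found by direct computation (see, for example,~\cite{CI}), and an asymptotic version of Anick's conjecture is proved in~\cite{IS17}. As far as we know, the range $d^2/4<r\le(d^2+d)/4$ was open for general $d$.

The use of binomial relations that move new generators past old ones follows the constructions of~\cite{Wis90,IS12}. The lower bound in~\cite{IS12} shows that this device alone cannot reach \eqref{eq:GS}; the new ingredient here is the deformation and its analysis. The matrix equations that govern it resemble the relations of deformed preprojective algebras of Crawley-Boevey and Holland~\cite{CBH}, although we use no results about those algebras.

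We do not prove the full formula for the Hilbert series in Anick's conjecture, and we do not treat groups or Lie algebras; see Section~\ref{sec:open}.

\subsection*{Overview of applications}

Over an infinite field, a generic quadratic algebra is finite-dimensional exactly when $r>d^2/4$, and the diagonal part of its Quillen homology is finite-dimensional exactly when $r<3d^2/4$. Our examples also show that a single quadratic relation can turn a PBW algebra of global dimension two and of exponential growth into a finite-dimensional algebra. Over the complex numbers, the Main Theorem gives the exact rank at which a generic translation-invariant nearest-neighbour spin chain stops having states of zero energy.

\subsection*{Plan of the paper}

Section~\ref{sec:rec} fixes notation and recalls the proof of \eqref{eq:GS} for quadratic algebras. Section~\ref{sec:ext} introduces the extension by two generators and describes its normal forms. Section~\ref{sec:nil} proves the criterion for an extension to be finite-dimensional, and shows that the criterion can be met again at the next step. Section~\ref{sec:min} proves the Main Theorem. Section~\ref{sec:appl} contains the applications.

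\section{Recollections}\label{sec:rec}

The ground field $\kk$ is arbitrary unless stated otherwise. Algebras are associative and unital. We write $E_{ij}$ for matrix units.

\subsection{Quadratic presentations}

A \emph{quadratic presentation} $\calP=(V,R)$ consists of finite-dimensional vector spaces $V$ and $R$ and a linear map $R\to V\otimes V$. It defines the graded algebra $A=\bigoplus_{n\ge0}A_n$, the quotient of the tensor algebra $T(V)$ by the ideal generated by the image of $R$. We say that $\calP$ has $\dim V$ generators and $\dim R$ relations. We allow the map $R\to V\otimes V$ to have a kernel, which is convenient at the first step of our induction. When it is injective, $H_1^Q(A)\cong V$ and $H_2^Q(A)\cong R$.

Let $\rho\in R$ have image $\sum_i v_i\otimes w_i$. If $f$ and $g$ are linear maps on $V$ whose values can be multiplied, we put
\[
\rho(f,g)=\sum_i f(v_i)\,g(w_i).
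\]

\subsection{The Golod--Shafarevich inequality}

\begin{proposition}[\cite{GS}]\label{prop:GS}
If a quadratic presentation with $d\ge1$ generators and $r$ relations defines a finite-dimensional algebra, then $r>d^2/4$.
\end{proposition}

\begin{proof}
For $n\ge1$ the sequence $A_{n-2}\otimes R\to A_{n-1}\otimes V\to A_n\to0$ is exact, where $A_{-1}=0$. So if $h(t)=\sum_n(\dim A_n)t^n$, then $(1-dt+rt^2)h(t)$ has non-negative coefficients and constant term $1$. When $h$ is a polynomial, it follows that $1-dt+rt^2>0$ for all $t>0$. This forces $r>d^2/4$.
\end{proof}

\subsection{Shortening of products}

We shall use finite-dimensionality through the following observation.

\begin{lemma}\label{lem:short}
Suppose that $A_N=0$, and let $n\ge N$. Let $f_1,\ldots,f_n$ be linear maps from $V$ to an algebra. Then every product $f_1(v_1)\cdots f_n(v_n)$ is a linear combination of products
\[
f_1(w_1)\cdots f_{j-1}(w_{j-1})\;\rho(f_j,f_{j+1})\;f_{j+2}(w_{j+2})\cdots f_n(w_n),
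\]
where $1\le j<n$, $\rho\in R$ and $w_i\in V$.
\end{lemma}

\begin{proof}
We have $A_n=0$, so $V^{\otimes n}$ is the sum of the images of the spaces $V^{\otimes(j-1)}\otimes R\otimes V^{\otimes(n-j-1)}$. Apply to this decomposition the linear map $v_1\otimes\cdots\otimes v_n\mapsto f_1(v_1)\cdots f_n(v_n)$.
\end{proof}

\section{Adjoining two generators}\label{sec:ext}

\subsection{The extension}

\begin{definition}\label{def:ext}
Let $\calP=(V,R)$ be a quadratic presentation, and let $p,q\in R^*$. The \emph{extension} $\calP[p,q]$ is the presentation with the space of generators $V\oplus\kk x\oplus\kk y$ and the space of relations $\kk\oplus V\oplus R$, the three summands giving the relations
\[
yx,\qquad vx-yv\quad(v\in V),\qquad
\tilde\rho=\rho-p(\rho)x^2-q(\rho)y^2\quad(\rho\in R).
\]
\end{definition}

If $\calP$ has $d$ generators and $r$ relations, then $\calP[p,q]$ has $d+2$ generators and $r+d+1$ relations. Thus the extension does not change the number $r-d^2/4$.

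In this section and the next one, $A$ is the algebra defined by $\calP$, and $B$ is the algebra defined by $\calP[p,q]$. Clearly $B/(x,y)=A$. In $B$ we have
\begin{equation}\label{eq:move}
y^jv=vx^j\qquad(v\in V,\ j\ge0).
\end{equation}
Consequently, if $\rho\in R$ has image $\sum_iv_i\otimes w_i$, then for all $j\ge0$
\begin{equation}\label{eq:across}
\begin{aligned}
\sum_i v_i\,y^j\,w_i&=\bigl(p(\rho)x^2+q(\rho)y^2\bigr)x^j,\\
\sum_i v_i\,x^j\,w_i&=y^j\bigl(p(\rho)x^2+q(\rho)y^2\bigr).
\end{aligned}
\end{equation}
So an old relation can still be applied when a power of $x$ or of $y$ stands between its two letters.

\subsection{Normal forms}

\begin{proposition}\label{prop:normal}
Suppose that $A_N=0$. Then $B$ is spanned by the elements
\begin{equation}\label{eq:normal}
x^a\,(y^{j_1}v_1)(y^{j_2}v_2)\cdots(y^{j_\ell}v_\ell)\,y^b,
\qquad v_i\in V,\quad 0\le\ell<N .
\end{equation}
In particular, if $x$ and $y$ are nilpotent in $B$, then $B$ is finite-dimensional.
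\end{proposition}

\begin{proof}
Consider a word in $x$, $y$ and elements of $V$, with $\ell$ letters from $V$. Replacing $vx$ by $yv$ lowers the number of letters $x$, so we may assume that no factor $vx$ occurs. If the word contains $yx$, it is zero. Otherwise all the letters $x$ stand at its beginning, and it has the shape \eqref{eq:normal}, with the same $\ell$.

If $\ell\ge N$, apply Lemma~\ref{lem:short} to the maps $f_i(v)=y^{j_i}v$. By \eqref{eq:across}, each $\rho(f_i,f_{i+1})$ is a polynomial in $x$ and $y$. So our word is a linear combination of words with $\ell-2$ letters from $V$, and induction on $\ell$ completes the proof.
\end{proof}

The following example shows that the nilpotence of $x$ and $y$ depends on $p$ and $q$ in a delicate way.

\begin{example}\label{ex:three}
Let $A=\kk\langle z\rangle/(z^2)$, and consider the extension
\[
B=\kk\langle z,x,y\rangle/(yx,\ zx-yz,\ z^2-x^2-\gamma y^2),\qquad\gamma\ne0 .
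\]
The equality $z\cdot z^2=z^2\cdot z$ gives $x^2z=(1-\gamma)y^2z+\gamma zy^2$. Multiplying by $y$ on the left and by $x$ on the right, we get $(1-\gamma)y^4z=0$. If $\gamma\ne1$, then $\gamma y^6=y^4z^2=0$ and $x^6=z^2x^4=zy^4z=0$, so $B$ is finite-dimensional. If $\gamma=1$, then $B$ has the representation $x\mapsto E_{11}$, $y\mapsto E_{22}$, $z\mapsto E_{12}+E_{21}$, so $x$ is not nilpotent.
\end{example}

\section{Nilpotence for deformed relations}\label{sec:nil}

\subsection{Obstructed pairs}

We shall show that representations like the one in Example~\ref{ex:three} are the only thing that can prevent $B$ from being finite-dimensional.

\begin{definition}
Let $\calP=(V,R)$ be a quadratic presentation, and let $p,q\in R^*$. A \emph{$(p,q)$-solution} consists of finite-dimensional vector spaces $X$, $Y$ and linear maps $a\colon V\to\Hom(X,Y)$, $b\colon V\to\Hom(Y,X)$ such that
\[
\rho(b,a)=p(\rho)\id_X,\qquad\rho(a,b)=q(\rho)\id_Y\qquad\text{for all }\rho\in R .
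\]
The pair $(p,q)$ is \emph{obstructed} if $X=Y=0$ in every $(p,q)$-solution.
\end{definition}

\begin{theorem}\label{th:criterion}
The algebra $B$ defined by $\calP[p,q]$ is finite-dimensional if and only if the algebra $A$ defined by $\calP$ is finite-dimensional and the pair $(p,q)$ is obstructed.
\end{theorem}

One implication is immediate. Suppose that $B$ is finite-dimensional. Then so is its quotient $A$. Any $(p,q)$-solution makes $X\oplus Y$ a $B$-module, on which $x$ and $y$ act as the projections onto $X$ and $Y$, and $v\in V$ acts as $a(v)+b(v)$. Since $B$ is graded and finite-dimensional, $x$ and $y$ are nilpotent. So both projections vanish.

\subsection{Proof of the criterion}

We now assume that $A_N=0$ for some $N\ge1$ and that $(p,q)$ is obstructed. By Proposition~\ref{prop:normal}, it is enough to prove that $x$ and $y$ are nilpotent.

Let $\calD$ be the subalgebra of $\Mat_2(B)$ generated by the idempotents $e=E_{11}$, $e'=E_{22}$ and the elements
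\[
\xi=x^3E_{11},\qquad\eta=y^3E_{22},\qquad
\alpha(v)=yvx\,E_{21},\qquad\beta(v)=xvy\,E_{12}\qquad(v\in V).
\]
It is graded, with $e,e'$ in degree $0$ and the other generators in degree $1$. From \eqref{eq:move}, \eqref{eq:across} with $j=2$, and $yx=0$, we obtain
\begin{equation}\label{eq:D}
\eta\,\alpha(v)=\alpha(v)\,\xi,\qquad
\rho(\beta,\alpha)=p(\rho)\,\xi^2,\qquad
\rho(\alpha,\beta)=q(\rho)\,\eta^2 .
\end{equation}
For instance, the only entry of $\rho(\beta,\alpha)$ that can be non-zero is
\[
x\Bigl(\sum_iv_iy^2w_i\Bigr)x=x\bigl(p(\rho)x^2+q(\rho)y^2\bigr)x^3=p(\rho)x^6 .
\]

There is no counterpart of the first identity in \eqref{eq:D} for $\beta$. Let $J$ be the ideal of $\calD$ generated by the homogeneous elements
\[
\delta(v)=\xi\,\beta(v)-\beta(v)\,\eta\qquad(v\in V),
\]
and put $\omega=\xi+\eta$. We show that $\omega$ is nilpotent modulo $J$, and that $J$ is nilpotent.

\begin{lemma}\label{lem:omega}
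Some power of $\omega$ belongs to $J$.
\end{lemma}

\begin{proof}
The element $\omega$ commutes with $e$, $e'$, $\xi$, $\eta$ and $\alpha(v)$, and it commutes with $\beta(v)$ modulo $J$. So it is central in $\calD/J$. Let $D$ be the quotient of $\calD/J$ by the ideal generated by $\omega-1$. In $D$ we have $\xi=e\omega=e$ and $\eta=e'\omega=e'$. Hence $D$ is spanned by $e$, $e'$ and the products in which factors $\alpha(v)$ and $\beta(v)$ alternate. Moreover, in $D$,
\[
\rho(\beta,\alpha)=p(\rho)e,\qquad\rho(\alpha,\beta)=q(\rho)e' .
\]
By Lemma~\ref{lem:short}, an alternating product with at least $N$ factors is a linear combination of shorter ones. Thus $D$ is finite-dimensional.

The spaces $X=eD$ and $Y=e'D$, with the operators of left multiplication by $\alpha(v)$ and $\beta(v)$, now form a $(p,q)$-solution. Since $(p,q)$ is obstructed, $D=X\oplus Y=0$. This means that $(1-\omega)g=1$ for some $g\in\calD/J$. Comparing homogeneous components, we see that the component of $g$ of degree $n$ is $\omega^n$. Only finitely many components are non-zero, so $\omega$ is nilpotent in $\calD/J$.
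\end{proof}

\begin{lemma}\label{lem:J}
We have $J^N=0$.
\end{lemma}

\begin{proof}
For a polynomial $f=\sum f_{ij}s^it^j\in\kk[s,t]$, put
\[
\beta_f(v)=\sum_{i,j}f_{ij}\,\xi^i\beta(v)\eta^j .
\]
Thus $\beta_1=\beta$ and $\beta_{s-t}=\delta$. By \eqref{eq:D},
\begin{equation}\label{eq:betaf}
\rho(\beta_f,\alpha)=p(\rho)\,\xi^2f(\xi,\xi),\qquad
\rho(\alpha,\beta_f)=q(\rho)\,\eta^2f(\eta,\eta).
\end{equation}
Call $f$ \emph{singular} if it is divisible by $s-t$. For singular $f$, both expressions in \eqref{eq:betaf} vanish. Call a product
\[
\beta_{f_1}(v_1)\,\alpha(w_1)\,\beta_{f_2}(v_2)\,\alpha(w_2)\cdots\alpha(w_{n-1})\,\beta_{f_n}(v_n)
\]
a \emph{string} of length $n$.

We claim that a string vanishes if at least $N$ of its polynomials $f_i$ are singular. We argue by induction on $n$. Such a string has $2n-1\ge N$ factors, so Lemma~\ref{lem:short} applies. It expresses the string as a linear combination of products in which two adjacent factors are replaced by $\rho(\beta_{f_i},\alpha)$ or by $\rho(\alpha,\beta_{f_i})$. There are three cases.
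\begin{itemize}
\item If $f_i$ is singular, the product is zero.
\item If $f_i$ is not singular and the replacement is $\rho(\beta_{f_i},\alpha)$, then it is followed by a factor of type $\beta_{f_{i+1}}$. By \eqref{eq:betaf}, we can absorb it into that factor by multiplying $f_{i+1}$ by $p(\rho)s^2f_i(s,s)$.
\item If $f_i$ is not singular and the replacement is $\rho(\alpha,\beta_{f_i})$, then it is preceded by a factor of type $\beta_{f_{i-1}}$. We can absorb it by multiplying $f_{i-1}$ by $q(\rho)t^2f_i(t,t)$.
\end{itemize}
In the last two cases we obtain a string of length $n-1$ that still has at least $N$ singular polynomials, and it vanishes by induction. For $n=N$, where the induction starts, only the first case occurs. This proves the claim.

The ideal $J^N$ is spanned by products of generators of $\calD$ and of $N$ elements $\delta(v)$. Consider a non-zero product of this kind. Each of its factors of type $\beta$ or $\delta$ lies in $e\calD e'$, and $\alpha(w)$ lies in $e'\calD e$. So the part between two consecutive factors of type $\beta$ or $\delta$ equals $\eta^i\alpha(w)\xi^j$ for some $i,j\ge0$ and $w\in V$. Absorb the powers of $\eta$ and $\xi$ into the neighbouring factors. The segment from the first factor of type $\beta$ or $\delta$ to the last one then becomes a string with at least $N$ singular polynomials. By the claim it is zero, a contradiction.
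\end{proof}

By Lemmas~\ref{lem:omega} and~\ref{lem:J}, $\omega$ is nilpotent. Since $\omega^n=x^{3n}E_{11}+y^{3n}E_{22}$, the elements $x$ and $y$ are nilpotent in $B$. This completes the proof of Theorem~\ref{th:criterion}. \qed

\subsection{Extensions have obstructed pairs}

To apply Theorem~\ref{th:criterion} repeatedly, we need an obstructed pair for the extension itself. One always exists.

\begin{proposition}\label{prop:next}
Let $\calP=(V,R)$ be a quadratic presentation, let $p,q\in R^*$, and let $\lambda\in R^*$ be non-zero. Define linear forms $p',q'$ on the space of relations of $\calP[p,q]$ by
\[
\begin{array}{c|ccc}
 & yx & vx-yv & \tilde\rho\\ \hline
p' & 1 & 0 & \lambda(\rho)\\
q' & 1 & 0 & 0
\end{array}
\]
Then the pair $(p',q')$ is obstructed.
\end{proposition}

\begin{proof}
Let $(X,Y,a,b)$ be a $(p',q')$-solution. The relation $yx$ gives
\[
b(y)a(x)=\id_X,\qquad a(y)b(x)=\id_Y .
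\]
So $a(x)\colon X\to Y$ and $b(x)\colon Y\to X$ are injective. The spaces are finite-dimensional, so both maps are bijective. Identify $Y$ with $X$ by means of $a(x)$, and put $T=b(x)$. Then
\begin{equation}\label{eq:gauge}
a(x)=b(y)=\id,\qquad b(x)=T,\qquad a(y)=T^{-1}.
\end{equation}
The relation $vx-yv$ gives $b(v)a(x)=b(y)a(v)$, that is, $b(v)=a(v)$ for all $v\in V$. Therefore, for every $\rho\in R$,
\[
\tilde\rho(b,a)=\rho(a,a)-p(\rho)T-q(\rho)T^{-1}=\tilde\rho(a,b).
\]
The left-hand side equals $\lambda(\rho)\id$, and the right-hand side equals $0$. Since $\lambda\ne0$, we conclude that $X=Y=0$.
\end{proof}

Call a quadratic presentation \emph{extendable} if it defines a finite-dimensional algebra and has an obstructed pair.

\begin{corollary}\label{cor:step}
If there is an extendable presentation with $d$ generators and $r\ge1$ relations, then there is one with $d+2$ generators and $r+d+1$ relations.
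\end{corollary}

\begin{proof}
Extend by an obstructed pair, and apply Theorem~\ref{th:criterion} and Proposition~\ref{prop:next}.
\end{proof}

\section{Algebras with the minimal number of relations}\label{sec:min}

\subsection{An explicit series}

Let $\varepsilon\in\{0,1\}$. Fix a non-zero element $\gamma\in\kk$, and assume that $\gamma\ne1$ if $\varepsilon=1$. For $m\ge1$, let $\calP_m$ be the presentation whose $d=2m+\varepsilon$ generators are
\[
z\ \ (\text{present only if }\varepsilon=1),\quad x_1,y_1,\quad\ldots,\quad x_m,y_m,
\]
and whose relations are
\begin{align}
&vx_i-y_iv\quad\text{for }1\le i\le m\text{ and each generator }v\text{ listed before }x_i,\label{eq:r1}\\
&y_ix_i-x_{i+1}^2-y_{i+1}^2\quad\text{for }1\le i<m,\qquad y_mx_m,\label{eq:r2}\\
&\varepsilon z^2-\gamma y_1^2-x_1^2-x_2^2-\cdots-x_m^2 .\label{eq:r3}
\end{align}
There are $m^2-m+\varepsilon m$ relations \eqref{eq:r1} and $m$ relations \eqref{eq:r2}. The total is $m^2+\varepsilon m+1=\lfloor d^2/4\rfloor+1$. For $\varepsilon=0$ and $\gamma=1$, this is the presentation displayed in the introduction.

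\begin{theorem}\label{th:series}
For every $m\ge1$, the presentation $\calP_m$ defines a finite-dimensional algebra.
\end{theorem}

\begin{proof}
Let $\calP_0$ be the presentation with $\varepsilon$ generators and one relation $\rho_0=\varepsilon z^2$; for $\varepsilon=0$ this relation has image zero. It defines the algebra $\kk$ or $\kk\langle z\rangle/(z^2)$. Put $p(\rho_0)=1$ and $q(\rho_0)=\gamma$.

This pair is obstructed. If $\varepsilon=0$, a solution satisfies $0=\id_X$ and $0=\gamma\id_Y$. If $\varepsilon=1$, it satisfies $b(z)a(z)=\id_X$ and $a(z)b(z)=\gamma\id_Y$. Then $a(z)=a(z)b(z)a(z)=\gamma a(z)$, so $a(z)=0$, and again $X=Y=0$. Since $\calP_1=\calP_0[p,q]$, Theorem~\ref{th:criterion} proves our statement for $m=1$.

Suppose that $\calP_m$ is an extension of $\calP_{m-1}$ and defines a finite-dimensional algebra. Let $\lambda$ be the linear form on the relations of $\calP_{m-1}$ that equals $1$ on \eqref{eq:r3} (on $\rho_0$, if $m=1$) and $0$ on the other listed relations. Proposition~\ref{prop:next} gives an obstructed pair $(p',q')$ for $\calP_m$. Extending by this pair has three effects: it adds the relations $y_{m+1}x_{m+1}$ and $vx_{m+1}-y_{m+1}v$, it subtracts $x_{m+1}^2+y_{m+1}^2$ from $y_mx_m$, and it subtracts $x_{m+1}^2$ from \eqref{eq:r3}. Thus $\calP_m[p',q']=\calP_{m+1}$, and Theorem~\ref{th:criterion} applies.
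\end{proof}

\subsection{The field with two elements}

A suitable $\gamma$ exists unless $\kk=\mathbb F_2$ and $d$ is odd. In that case we start the induction from three generators.

\begin{proposition}\label{prop:two}
Over a field of characteristic $2$, the presentation with generators $z,x,y$ and relations
\[
yx,\qquad zx-yz,\qquad F=z^2+x^2+y^2+xz
\]
is extendable.
\end{proposition}

\begin{proof}
In the algebra defined by these relations we have $zx^2=y^2z$ and $zxz=yz^2=y^3$. Therefore
\begin{align*}
z\cdot z^2&=z(x^2+y^2+xz)=y^2z+zy^2+y^3,\\
z^2\cdot z&=x^2z+y^2z+x(x^2+y^2+xz)=y^2z+x^3+xy^2 .
\end{align*}
So $zy^2+y^3=x^3+xy^2$. Multiplying by $x$ on the right gives $x^4=0$. Then $y^4z=zx^4=0$, and $y^6=y^4z^2=0$. The identity $zy^jz=z^2x^j=(x^2+y^2+xz)x^j$ lowers the number of letters $z$. As in Proposition~\ref{prop:normal}, the algebra is therefore spanned by the words $x^ay^b$ and $x^ay^jzy^b$, and it is finite-dimensional.

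Let $p$ take the values $1,0,1$ on the three relations, and let $q$ take the values $1,0,0$. In a $(p,q)$-solution we may identify $Y$ with $X$ so that \eqref{eq:gauge} holds. The relation $zx-yz$ gives $b(z)=a(z)=:C$ and $CT=T^{-1}C$. The relation $F$ gives
\[
\id=F(b,a)-F(a,b)=(T-\id)\,C .
\]
So $T-\id$ is invertible, and its inverse $C$ commutes with $T$. It follows that $T=T^{-1}$, that is, $(T-\id)^2=0$. An invertible operator has square zero only on the zero space. Hence $(p,q)$ is obstructed.
\end{proof}

\subsection{Proof of the Main Theorem}

The inequalities $d^2/4<r\le d^2$ are necessary by Proposition~\ref{prop:GS}, and because $\dim V\otimes V=d^2$.

For the converse, we first take $r=\lfloor d^2/4\rfloor+1$. For $d=1$ we use $\kk\langle z\rangle/(z^2)$. For $d\ge2$ we use Theorem~\ref{th:series}, unless $\kk=\mathbb F_2$ and $d$ is odd. In the remaining case we use Proposition~\ref{prop:two} and Corollary~\ref{cor:step}. In each case the relations are linearly independent, since otherwise the algebra would be infinite-dimensional by Proposition~\ref{prop:GS}. For larger $r\le d^2$, enlarge the space of relations arbitrarily; this replaces the algebra by a quotient. \qed

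\section{Applications}\label{sec:appl}

\subsection{Generic quadratic algebras}

Let $\kk$ be infinite, and let $\dim V=d\ge1$. Quadratic algebras with $r$ independent relations are parametrised by the Grassmannian $\Gr(r,V\otimes V)$. Write $A(R)$ for the algebra that corresponds to a point $R$.

\begin{theorem}\label{th:generic}
If $d^2/4<r\le d^2$, then there are an integer $N$ and a dense Zariski open subset of $\Gr(r,V\otimes V)$ on which $A(R)_N=0$. If $r\le d^2/4$, then every $A(R)$ is infinite-dimensional.
\end{theorem}

\begin{proof}
The equality $A(R)_N=0$ says that the map
\[
\bigoplus_{j=1}^{N-1}V^{\otimes(j-1)}\otimes R\otimes V^{\otimes(N-j-1)}\longrightarrow V^{\otimes N}
\]
is surjective. This is an open condition on $R$. By the Main Theorem it holds at some point for some $N$, and the Grassmannian is irreducible. The second statement is Proposition~\ref{prop:GS}.
\end{proof}

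The \emph{diagonal part} of the Quillen homology of a quadratic algebra is the sum of the components of $H_i^Q(A)$ of internal degree $i$, for $i\ge1$. It is the part seen by Koszul duality: these components are dual to the components of the quadratic dual algebra $A^!=T(V^*)/(R^\perp)$; see~\cite[Chapter~1]{PP}.

\begin{corollary}
The diagonal part of the Quillen homology of $A(R)$ is finite-dimensional for generic $R$ if $r<3d^2/4$, and is infinite-dimensional for all $R$ if $r\ge3d^2/4$. In particular, for $d^2/4<r<3d^2/4$, a generic quadratic algebra and its quadratic dual are both finite-dimensional.
\end{corollary}

\begin{proof}
The map $R\mapsto R^\perp$ is an isomorphism of Grassmannians, and $\dim R^\perp=d^2-r$. Apply Theorem~\ref{th:generic} to $A^!$.
\end{proof}

\subsection{One relation away from a PBW algebra}

Without the last relation, the algebras of Theorem~\ref{th:series} have the simplest possible Gr\"obner bases.

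\begin{proposition}
The relations \eqref{eq:r1} and \eqref{eq:r2} form a Gr\"obner basis without overlaps. The algebra $A^\circ$ that they define is Koszul, has global dimension two, and has the Hilbert series
\[
\frac{1}{(1-mt)\bigl(1-(m+\varepsilon)t\bigr)} .
\]
The ideal of $A^\circ$ generated by the single quadratic element \eqref{eq:r3} has finite codimension.
\end{proposition}

\begin{proof}
Use the degree-lexicographic order with $z>y_1>\cdots>y_m>x_1>\cdots>x_m$. The relations \eqref{eq:r1} have the leading monomials $zx_i$ (if $\varepsilon=1$), $y_jx_i$ and $y_ix_j$, where $j<i$. The relations \eqref{eq:r2} have the leading monomials $y_ix_i$. So the leading monomials are exactly the words $ux_j$ in which $u$ is a generator other than $x_1,\ldots,x_m$.

No two of these words overlap, so the relations form a Gr\"obner basis by the diamond lemma~\cite{Bergman}. A normal word is a word in the $x_j$ followed by a word in the other generators, which gives the Hilbert series. The only Anick chains are the generators and the leading monomials, so $H_i^Q(A^\circ)=0$ for $i\ge3$ by~\cite{Anick86}; see also~\cite{DK}. The last statement is Theorem~\ref{th:series}.
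\end{proof}

For $d\ge3$, the algebra $A^\circ$ has exponential growth.

\subsection{Spin chains}

Let $V=\mathbb C^d$ with its standard Hermitian form, and let $\Pi$ be the orthogonal projection onto a subspace $R\subset V\otimes V$ of dimension $r$. Consider the Hamiltonian $\mathsf H_n=\sum_{j=1}^{n-1}\Pi_{j,j+1}$ on $V^{\otimes n}$, where $\Pi_{j,j+1}$ acts on the factors $j$ and $j+1$. The chain is called \emph{frustrated} if $\ker\mathsf H_n=0$. The threshold $d^2/4$ for generic chains appears in the work of Movassagh, Farhi, Goldstone, Nagaj, Osborne and Shor~\cite{MFGNOS}. It is exact even when the same projection is used on every bond.

\begin{corollary}
If $r>d^2/4$, there is an integer $N$ such that, for almost every $\Pi$ of rank $r$, the chain is frustrated for all $n\ge N$. If $r\le d^2/4$, it is never frustrated.
\end{corollary}

\begin{proof}
The summands of $\mathsf H_n$ are non-negative. So $\ker\mathsf H_n$ is the orthogonal complement of the sum of the spaces $V^{\otimes(j-1)}\otimes R\otimes V^{\otimes(n-j-1)}$, and its dimension is $\dim A(R)_n$. A proper Zariski closed subset of the Grassmannian has measure zero, so Theorem~\ref{th:generic} gives the result.
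\end{proof}

\subsection{What remains open}\label{sec:open}

Our argument does not compute the Hilbert series of a generic algebra with $r>d^2/4$. For $d=2m$ and $r=m^2+1$, the coefficient of $t^n$ in $(1-dt+rt^2)^{-1}$ is the imaginary part of $(m+\sqrt{-1})^{n+1}$. Anick's conjecture thus predicts that the algebra vanishes from a degree close to $\pi m$ onwards. The proof above gives no comparable bound.

The relation $vx=yv$ distinguishes left from right multiplication, so the construction does not carry over directly to Lie algebras or to finite $p$-groups. For algebras of Lie type, the corresponding conjecture of Fr\"oberg and L\"ofwall is recalled in~\cite[Section~5]{LSV}. The Main Theorem does show that no improvement of the bound for $p$-groups can follow from an argument valid for all finite-dimensional local algebras.

\begin{thebibliography}{99}

\bibitem{Anick82} D.~J. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra \textbf{78} (1982), 120--140.

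\bibitem{Anick86} D.~J. Anick, \emph{On the homology of associative algebras}, Trans. Amer. Math. Soc. \textbf{296} (1986), 641--659.

\bibitem{Anick87} D.~J. Anick, \emph{Generic algebras and CW complexes}, in: Algebraic Topology and Algebraic $K$-Theory, Ann. of Math. Stud. \textbf{113}, Princeton Univ. Press, 1987, 247--321.

\bibitem{Bergman} G.~M. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. \textbf{29} (1978), 178--218.

\bibitem{CI} P. Cameron and N. Iyudu, \emph{Graphs of relations and Hilbert series}, J. Symbolic Comput. \textbf{42} (2007), 1066--1078.

\bibitem{CBH} W. Crawley-Boevey and M.~P. Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. \textbf{92} (1998), 605--635.

\bibitem{DK} V. Dotsenko and A. Khoroshkin, \emph{Quillen homology for operads via Gr\"obner bases}, Doc. Math. \textbf{18} (2013), 707--747.

\bibitem{Ershov} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. \textbf{22} (2012), no.~5, 1230001.

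\bibitem{GS} E.~S. Golod and I.~R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{IS12} N. Iyudu and S. Shkarin, \emph{Finite dimensional semigroup quadratic algebras with the minimal number of relations}, Monatsh. Math. \textbf{168} (2012), 239--252.

\bibitem{IS17} N. Iyudu and S. Shkarin, \emph{Asymptotically optimal $k$-step nilpotency of quadratic algebras and the Fibonacci numbers}, Combinatorica \textbf{37} (2017), 465--479.

\bibitem{LSV} D. Limbu, L.~M. \c{S}ega and A. Vraciu, \emph{A study of maximal shifts in the minimal graded free resolution of the residue field}, arXiv:2606.07456.

\bibitem{MFGNOS} R. Movassagh, E. Farhi, J. Goldstone, D. Nagaj, T.~J. Osborne and P.~W. Shor, \emph{Unfrustrated qudit chains and their ground states}, Phys. Rev. A \textbf{82} (2010), 012318.

\bibitem{PP} A. Polishchuk and L. Positselski, \emph{Quadratic Algebras}, University Lecture Series \textbf{37}, Amer. Math. Soc., 2005.

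\bibitem{Vinberg} E.~B. Vinberg, \emph{On the theorem concerning the infinite-dimensionality of an associative algebra}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{29} (1965), 209--214.

\bibitem{Wis81} J. Wisliceny, \emph{Zur Darstellung von pro-$p$-Gruppen und Lieschen Algebren durch Erzeugende und Relationen}, Math. Nachr. \textbf{102} (1981), 57--78.

\bibitem{Wis90} J. Wisliceny, \emph{Konstruktion nilpotenter assoziativer Algebren mit wenig Relationen}, Math. Nachr. \textbf{147} (1990), 75--82.

\end{thebibliography}

\end{document}
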